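\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bm}{\mathbf m}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

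\title{Global well-posedness of cubic NLS on the line\\ at finite mass density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the one-dimensional cubic nonlinear Schr\"odinger equation, focusing or defocusing, is globally well-posed for all stationary initial data with finite mass per unit length. No boundedness, smoothness, independence, or arithmetic condition is needed. In particular, the equation defines a continuous group on the Besicovitch space of all sums of plane waves with square summable coefficients. We also treat individual data whose mass grows at most linearly, and hence every bounded measurable function. Their smooth approximations converge at all times after the Hasimoto transform, and in the defocusing case the solutions themselves converge up to a time-dependent phase. The main tool is a locality estimate which depends on the solutions only through their mass. It follows from the trace formula and subharmonicity in the spectral parameter.
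\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:nls}
 iq_t=-q_{xx}+2\mu|q|^2q,\qquad q(0)=q_0,
\end{equation}
on the line, in the defocusing case $\mu=1$ and the focusing case $\mu=-1$. Its basic conserved quantity is the mass $\int|q|^2\dd x$. Finite mass suffices for global well-posedness, by the theorems of Tsutsumi \cite{Tsutsumi} on the line and Bourgain \cite{Bourgain93} on the circle. For decaying data, the complete integrability found by Zakharov and Shabat \cite{ZS} even gives well-posedness in $H^s(\R)$ for $s>-1/2$ \cite{HGKV}.

Many natural data have infinite mass and no period. Examples are the sums
\begin{equation}\label{eq:planewaves}
 q_0(x)=\sum_{k}c_ke^{i\xi_kx}
\end{equation}
with arbitrary distinct real frequencies, and the homogeneous random wave fields of integrable turbulence \cite{Zakharov}. What they have instead is a mass per unit length, which equals $\sum|c_k|^2$ for \eqref{eq:planewaves} and is formally conserved. Does finiteness of this quantity suffice to solve the equation?

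Klaus \cite{Klaus} recently proved global well-posedness of the defocusing equation in the modulation space $M^{\infty,1}(\R)$, which covers \eqref{eq:planewaves} when $\sum|c_k|<\infty$. Kotani, Wang, Xu, and Zhang \cite{KWXZ} treated both signs for smoother bounded data. These well-posedness theorems continue a local solution by means of an a priori bound. At finite mass density there is no local solution to start from. The data may have arbitrarily large concentrations of mass, and waves of high frequency may arrive from arbitrarily far away.

We show that the answer is nevertheless yes, for both signs.

\subsection*{Main results}
\addcontentsline{toc}{subsection}{Main results}

Fix a probability space $(\Omega,\Prob)$. A \emph{stationary field} is a random element of $L^2_\loc(\R)$ whose law is invariant under translations. Its \emph{mass density} is
\[
 \varrho(q)=\E\int_0^1|q|^2\dd x.
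\]
Let $\cX$ be the set of stationary fields with $\varrho(q)<\infty$. It is a complete metric space in which $q_n\to q$ means that $\E\int_I|q_n-q|^2\dd x\to0$ for every bounded interval $I$. Let $\cX^\infty$ consist of the fields whose realizations lie in a deterministic bounded subset of $C_b^\infty(\R)$. This set is dense in $\cX$. On it, \eqref{eq:nls} can be solved classically for each realization by \cite{KWXZ}; we denote the resulting flow by $\Phi_t$.

\begin{theorem}[Global well-posedness]\label{thm:main}
Let $\mu=\pm1$. The map $(t,q_0)\mapsto\Phi_tq_0$ extends uniquely from $\R\times\cX^\infty$ to a continuous map $\R\times\cX\to\cX$. The extension satisfies
\[
 \Phi_{t+s}=\Phi_t\Phi_s,\qquad \varrho(\Phi_tq_0)=\varrho(q_0).
\]
\end{theorem}

As in \cite{KT,HGKV}, well-posedness here means continuous extension of the smooth flow. The solutions satisfy the weak form \eqref{eq:weak} of the equation, which is only quadratic in $q$. We do not prove uniqueness among all such weak solutions.

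The Besicovitch space $B^2$ is the Hilbert space of all series \eqref{eq:planewaves} with norm $(\sum|c_k|^2)^{1/2}<\infty$. It contains every Bohr almost periodic function.

\begin{corollary}[Almost periodic data]\label{cor:ap}
The solution map of \eqref{eq:nls} extends uniquely from trigonometric polynomials to a continuous map $\R\times B^2\to B^2$. It is a group, and it preserves the norm and the property of having frequencies in a given subgroup of $\R$. In particular, the quasiperiodic problem with $\nu$ rationally independent frequencies is globally well-posed in $L^2(\mathbb T^\nu)$ for every $\nu$.
\end{corollary}

Theorem~\ref{thm:main} also justifies replacing a random field by a sample in a large periodic box.

\begin{corollary}[Large periods]\label{cor:periodic}
Let $q_0\in\cX$, and let $y$ be uniform on $[0,1]$ and independent of $q_0$. Let $q^{(L)}$ be the solution from \cite{Bourgain93} whose datum is the $L$-periodic extension of $q_0|_{[-yL,(1-y)L)}$. Then $q^{(L)}(t)\to\Phi_tq_0$ in $\cX$ as $L\to\infty$, locally uniformly in $t$.
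\end{corollary}

Our second theorem is deterministic. Let $\fM$ be the space of $q\in L^2_\loc(\R)$ with
\[
 \norm q_\fM^2=\sup_{R\ge1}\frac1R\int_{-R}^R|q|^2\dd x<\infty.
\]
It contains $L^\infty$ and $L^2_{\mathrm{uloc}}$. Singularities do form in this class. For $c>0$, the function
\[
 \frac c{\sqrt{1-t}}\exp\Bigl(-\frac{ix^2}{4(1-t)}+2i\mu c^2\log(1-t)\Bigr)
\]
solves \eqref{eq:nls} with a bounded datum, and both its local mass and its phase diverge at $t=1$. To obtain a statement valid at all times we use the Hasimoto transform \cite{Hasimoto,ZT}. Put
\[
 \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
 Q=\begin{pmatrix}0&q\\\mu\bar q&0\end{pmatrix},\quad
 G=\left\{\begin{pmatrix}\alpha&\beta\\\mu\bar\beta&\bar\alpha\end{pmatrix}:
 |\alpha|^2-\mu|\beta|^2=1\right\}.
\]
The \emph{frame} of a smooth solution is the map $F:\R^2\to G$ given by
\begin{equation}\label{eq:frame}
 F_x=QF,\qquad F_t=i\sigma_3(Q_x-\mu|q|^2)F,\qquad F(0,0)=\Id.
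\end{equation}
Let $H\subset G$ be the diagonal subgroup. The quotient $\Y=H\backslash G$ is the hyperbolic plane if $\mu=1$ and the sphere if $\mu=-1$. The \emph{spin field} $S=HF$ is a Schr\"odinger map into $\Y$, and $S(t)$ determines $q(t)$ up to a constant phase. If $\mu=-1$, then $S$ is the unit tangent of a curve $\Gamma(t,\cdot)$ in $\R^3$, the \emph{filament}, which moves by the binormal flow and satisfies $\Gamma(0,0)=0$.

\begin{theorem}[Data of linearly growing mass]\label{thm:det}
Let $q_0\in\fM$. Let $q_n$ be solutions whose data $q_{0,n}\in C_b^\infty$ are bounded in $\fM$ and converge to $q_0$ weakly in $L^2_\loc$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For either sign, the spin fields of $q_n$ converge in $C(\R;L^2_\loc(\R;\Y))$.
\item If $\mu=1$, there are real measurable functions $\theta_n(t)$ such that $e^{i\theta_n}q_n$ converges in $L^1_\loc(\R;H^{-s}_\loc(\R))$ for every $s>0$.
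\item If $\mu=-1$, the filaments converge locally uniformly on $\R^2$. Here the hypotheses involving $\fM$ may be weakened to
\begin{equation}\label{eq:weighted}
 \lim_{R\to\infty}\sup_n\int\frac{|q_{0,n}|^2}{R^2+x^2}\dd x=0.
\end{equation}
\end{enumerate}
The limits depend only on $q_0$; in \textup{(ii)} this is meant up to a time-dependent phase.
\end{theorem}

Thus every bounded measurable datum has a canonical global defocusing evolution modulo phase. Part (iii) applies to every $q_0$ with $(1+|x|)^{-1}q_0\in L^2$. We have not proved the focusing analogue of (ii).

Molinet \cite{Molinet} showed that the periodic flow is discontinuous from weak $L^2(\mathbb T)$ to distributions, because weak limits acquire an extra phase. So the phases in (ii) cannot be omitted, and $L^2$ cannot be replaced by a Sobolev space of negative order in Theorem~\ref{thm:main} or Corollary~\ref{cor:ap}.

\subsection*{Previous results and almost periodic initial data}
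\addcontentsline{toc}{subsection}{Previous results and almost periodic initial data}

Local solutions for non-decaying data were constructed by Oh \cite{Oh} for absolutely convergent series \eqref{eq:planewaves}, and by Dodson--Soffer--Spencer \cite{DSS} for bounded analytic data. Work towards a mean-square theory has relied on dispersion. Klaus \cite{KlausStr} proved a time-averaged $L^4$ Strichartz estimate for two frequencies. Schippa \cite{Schippa} obtained local well-posedness in $H^s(\mathbb T^\nu)$ for $s>(\nu-1)/2$ and showed that the solution map is not $C^3$ below this exponent. Corollary~\ref{cor:ap} is global in time, and for $\nu\ge2$ it lies strictly below the range accessible to iteration.

The closest global results are \cite{Klaus} and \cite{KWXZ}. The first builds a positive conserved density from Weyl functions. It treats those almost periodic functions that are limits of trigonometric polynomials in $M^{\infty,1}$, and it points out that general Bohr almost periodic or bounded data are not covered. The second uses the Sato--Segal--Wilson theory and requires five bounded derivatives. We use \cite{KWXZ} for the smooth flow, but our estimates do not depend on the size of its bounds.

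Deift \cite{Deift} asked whether almost periodic data for KdV give global solutions that are almost periodic in time. For defocusing NLS the analogous statement holds for small analytic Diophantine data \cite{FLLZ}, but Zhang \cite{Zhang} has shown that it fails for some smooth limit periodic data. For KdV even spatial almost periodicity in the sense of Bohr can be lost \cite{CKV}. Corollary~\ref{cor:ap} shows that global existence, stability, and spatial almost periodicity hold for NLS without any restriction, once almost periodicity is understood in the sense of Besicovitch.

\paragraph{Random data.}
Unbounded stationary data have mostly been studied when their law is invariant under the flow. Examples are the Gibbs measure for NLS on the line \cite{Bourgain00}, white noise for KdV on the line \cite{KMV}, and, very recently, white noise for NLS on the circle \cite{WN}. White noise has infinite mass density and is not covered here. On the other hand, Theorem~\ref{thm:main} needs no invariant measure. It applies, for instance, to every stationary Gaussian field of finite variance.

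\subsection*{Proof strategy}
\addcontentsline{toc}{subsection}{Proof strategy}

Consider two decaying solutions of mass at most $M$ whose data agree on $[-R,R]$. Let $\Psi_1,\Psi_2$ be the fundamental matrices of their Lax pairs. The quotient $D=\Psi_1\Psi_2^{-1}$ is entire in the spectral parameter $\lambda$, and the off-diagonal entry $\beta$ of $D|_{\lambda=0}$ measures the distance between the spin fields. When $D$ is written in terms of Jost solutions, the growing exponentials cancel for $|t|\le T$ and $|\lambda|\lesssim R/T$. The logarithms of the remaining factors have integrals $O(M)$ along vertical lines, by the trace formula. Subharmonicity then gives, for $M\lesssim R$,
\begin{equation}\label{eq:strategy}
 \sup_{|t|\le T}\norm{\beta(t)}_{L^2(-R/4,R/4)}\lesssim R^{-1/2}.
\end{equation}
This is summable over dyadic $R$. Sections~\ref{sec:jost}--\ref{sec:localmass} prove \eqref{eq:strategy} and deduce Theorem~\ref{thm:det}.

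Comparing two potentials through an entire quotient is a classical device of inverse spectral theory; see Bennewitz's proof \cite{Bennewitz} of Simon's local Borg--Marchenko theorem \cite{Simon}. What we add is a quantitative, time-dependent version controlled by the mass alone.

Two things are still needed for Theorem~\ref{thm:main}: strong convergence and the phase. The mass density cannot increase in the limit. Since Theorem~\ref{thm:det} requires only weak convergence of the data, it can also be applied backwards in time, and so the density is conserved (Section~\ref{sec:density}). This adapts a standard reversibility argument for conservation of energy \cite[Chapter~3]{Cazenave}. It follows that the moduli $|q_n|$ converge strongly. Finally, the relative phase of two solutions is driven by $|q_1|^2-|q_2|^2$, up to terms containing $\beta$. Hence the phases converge too (Section~\ref{sec:phase}).

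\section{Smooth solutions and the Hasimoto transform}\label{sec:smooth}

We collect the facts about smooth solutions that are used later. Matrices carry the Hilbert--Schmidt norm unless stated otherwise.

\begin{theorem}[{Kotani--Wang--Xu--Zhang \cite[Theorem~4]{KWXZ}}]\label{thm:KWXZ}
For $\mu=\pm1$ and $q_0\in C_b^\infty$, equation \eqref{eq:nls} has a solution in $C^\infty(\R;C_b^\infty)$. It is unique among classical solutions for which $q$ and $q_x$ are bounded on finite time strips. Bounded sets of data in $C_b^\infty$ give solutions that are bounded in $C_b^\infty$, uniformly on compact time intervals.
\end{theorem}

We call these solutions \emph{smooth}. The Arzel\`a--Ascoli theorem and uniqueness give the following \emph{local continuity}: if the data are bounded in $C_b^\infty$ and converge locally uniformly, then the solutions converge locally uniformly with all derivatives. The same then holds for their frames and filaments. We also use the classical fact that Schwartz data give Schwartz solutions.

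Equation \eqref{eq:nls} is the compatibility condition for the Lax pair
\begin{equation}\label{eq:lax}
 \Psi_x=(\lambda\sigma_3+Q)\Psi,\qquad
 \Psi_t=i\bigl(2\lambda^2\sigma_3+2\lambda Q+\sigma_3Q_x-\mu|q|^2\sigma_3\bigr)\Psi.
\end{equation}
Let $\Psi(t,x,\lambda)$ be the solution with $\Psi(0,0,\lambda)=\Id$. It is entire in $\lambda$, has determinant one, and satisfies
\begin{equation}\label{eq:symmetry}
 \Psi_{22}(\lambda)=\overline{\Psi_{11}(-\bar\lambda)},\qquad
 \Psi_{21}(\lambda)=\mu\overline{\Psi_{12}(-\bar\lambda)}.
\end{equation}
Thus $\Psi\in G$ for $\lambda\in i\R$. The frame is $F=\Psi|_{\lambda=0}$. For $\mu=-1$ the filament is given by Sym's formula \cite{Sym}, $\Gamma=\Psi^{-1}\partial_\lambda\Psi|_{\lambda=0}$, where traceless Hermitian matrices are identified with $\R^3$.

The symmetries of the equation act on frames as follows:
\begin{equation}\label{eq:covariance}
\begin{aligned}
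 q(t_0+\cdot,x_0+\cdot)&\quad\text{has the frame}\quad F(t_0+\cdot,x_0+\cdot)F(t_0,x_0)^{-1},\\
 e^{2i\gamma}q&\quad\text{has the frame}\quad e^{i\gamma\sigma_3}Fe^{-i\gamma\sigma_3}.
\end{aligned}
\end{equation}

For $F_1,F_2\in G$ we always denote the first row of $F_1F_2^{-1}$ by $(\alpha,\beta)$. We normalize the distance on $\Y$ so that $d=d(HF_1,HF_2)$ satisfies $|\beta|=\sinh d$ if $\mu=1$, and $|\beta|=\sin d$ with $d\le\pi/2$ if $\mu=-1$. In both cases $d\le2|\beta|$, and $G$ acts on $\Y$ from the right by isometries. The space $L^2(I;\Y)$ has the complete metric $\norm{d(S_1,S_2)}_{L^2(I)}$.

Let $I$ be an interval containing $0$. For locally square integrable $p$ on $I$, let $P$ be the matrix $Q$ built from $p$, and solve $F_p'=PF_p$, $F_p(0)=\Id$. We call $p$ a \emph{potential} of a curve $S:I\to\Y$ if $S=HF_p\,g$ for some $g\in G$.

\begin{lemma}[Potentials of curves]\label{lem:potential}
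Two potentials of the same curve differ by a constant phase. Moreover, if $I$ is bounded, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $p_n\rightharpoonup p$ in $L^2(I)$, then the fundamental matrices of $\psi'=(\lambda\sigma_3+P_n)\psi$ converge to that for $p$, uniformly on $I$ and locally uniformly in $\lambda$.
\item Suppose that $p_n$ is bounded in $L^2(I)$ and $HF_{p_n}g_n\to S$ in $L^2(I;\Y)$. Then $g_n$ is bounded in $G$, and every weak limit point of $p_n$ is a potential of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F_pg=h(x)F_{\tilde p}\tilde g$ with $h(x)\in H$, then $P=h'h^{-1}+h\tilde Ph^{-1}$. The diagonal part of this equation gives $h'=0$, which proves the first claim.

In (i) the matrices are bounded in $H^1(I)$, locally uniformly in $\lambda$, and are holomorphic in $\lambda$. Every uniform limit point solves the integral equation for $p$.

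In (ii) the $F_{p_n}$ are uniformly bounded, so $Hg_n$ stays at bounded distance from every point of the curve $HF_{p_n}g_n$. These curves converge in $L^2$, so $Hg_n$ is bounded. Since $H$ is compact, $g_n$ is bounded. Now pass to a subsequence and use (i).
\end{proof}

For $S\in L^2(I;\Y)$ put $\cE_I(S)=\norm p_{L^2(I)}^2$ if $S$ has a potential $p\in L^2(I)$, and $\cE_I(S)=\infty$ otherwise. This functional is $G$-invariant, and it is lower semicontinuous by the lemma.

The next identities describe how two frames move relative to each other.

\begin{lemma}[Relative frame]\label{lem:relative}
For two smooth solutions $q_1,q_2$, put $Y=q_1\bar\beta+\bar q_2\beta$. Then
\begin{gather}
 \alpha_x=\mu(q_1\bar\beta-\bar q_2\beta),\qquad
 \beta_x=q_1\bar\alpha-q_2\alpha,\label{eq:relx}\\
 \alpha_t=i\mu\bigl[Y_x-2(|q_1|^2-|q_2|^2)\alpha\bigr].\label{eq:relt}
\end{gather}
\end{lemma}

\begin{proof}
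Differentiating $F_1F_2^{-1}$ by means of \eqref{eq:frame} gives \eqref{eq:relx} and
\[
 \alpha_t=i\mu\bigl[q_{1,x}\bar\beta+\bar q_{2,x}\beta-(|q_1|^2-|q_2|^2)\alpha\bigr].
\]
By \eqref{eq:relx}, $q_1\bar\beta_x+\bar q_2\beta_x=(|q_1|^2-|q_2|^2)\alpha$. This yields \eqref{eq:relt}.
\end{proof}

\section{Jost solutions and the trace inequality}\label{sec:jost}

In this section $q$ is a Schwartz solution of mass at most $M$, and $\lambda=\kappa+i\xi$ with $\kappa\ge0$. We bound its Jost solutions on average over $\xi$, using only $M$.

We recall the standard facts; see \cite{FT}. Put
\[
 \vartheta=\lambda x+2i\lambda^2t,\qquad\text{so that}\qquad \Rea\vartheta=\kappa(x-4\xi t).
\]
The system \eqref{eq:lax} has vector solutions $e^{\vartheta}m_-$ and $e^{-\vartheta}m_+$ with $m_-\to(1,0)^T$ as $x\to-\infty$ and $m_+\to(0,1)^T$ as $x\to+\infty$. They are holomorphic for $\kappa>0$ and continuous for $\kappa\ge0$. Let $\bm=(m_{jk})$ be the matrix with columns $m_-,m_+$. Its determinant $a(\lambda)$ does not depend on $(t,x)$. For $\kappa>0$, the limits of $m_-$ and $m_+$ at the opposite ends are $(a,0)^T$ and $(0,a)^T$. As $\lambda=\kappa\to+\infty$,
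\begin{equation}\label{eq:asymptotics}
 2\mu\kappa(m_{11}-1)\to\int_{-\infty}^x|q|^2,\quad
 2\mu\kappa(m_{22}-1)\to\int_x^\infty|q|^2,\quad
 2\mu\kappa(a-1)\to\int_\R|q|^2.
\end{equation}
Away from the zeros of $a$,
\begin{equation}\label{eq:PsiJost}
 \Psi(t,x)=\bm(t,x)e^{\vartheta\sigma_3}\bm(0,0)^{-1}.
\end{equation}

Write $X^\off$ for the off-diagonal part of a matrix $X$, and define
\[
 w=\max\bigl(1,\tfrac12\norm\bm\bigr)\max\bigl(1,|a|^{-1}\bigr),\qquad
 \varepsilon=\frac{\norm{\bm^\off}}{\norm\bm}.
\]
Then
\begin{equation}\label{eq:mbounds}
 \norm{\bm^{\pm1}}\le2w,\qquad \norm{(\bm^{\pm1})^\off}\le2w\varepsilon.
\end{equation}

\begin{lemma}[Averaged Jost bounds]\label{lem:jost}
For all $\kappa>0$ and $t,x\in\R$,
\begin{align}
 \int_\R\log w(t,x,\kappa+i\xi)\dd\xi&\le\pi M,\label{eq:logw}\\
 \kappa\int_\R\int_\R\varepsilon(t,y,\kappa+i\xi)^2\dd y\dd\xi&\le\pi M.\label{eq:eps}
\end{align}
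If $\mu=1$, then $|m_{11}|^2-|m_{21}|^2\ge1$ for $\kappa\ge0$.
\end{lemma}

\begin{proof}
The first column satisfies $\partial_xm_{11}=qm_{21}$ and $\partial_xm_{21}=-2\lambda m_{21}+\mu\bar qm_{11}$. Hence $N=|m_{11}|^2-\mu|m_{21}|^2$ obeys
\[
 N_x=4\mu\kappa|m_{21}|^2,\qquad N(-\infty)=1,
\]
and $N(+\infty)=|a|^2$ if $\kappa>0$. For $\mu=-1$ we obtain $|m_-|\le1$ and $|a|\le1$. For $\mu=1$ we obtain $N\ge1$, and so $|a|\ge1$, $|m_{11}|\ge1$, and $|m_-|^2\le2|m_{11}|^2$. In both cases $0<N\le|m_-|^2$. Integrating $N_x/N$ gives
\begin{equation}\label{eq:content}
 2\kappa\int_\R\frac{|m_{21}|^2}{|m_-|^2}\dd x\le\mu\log|a|.
\end{equation}
The same statements hold for $m_+$, with $m_{22},m_{12}$ in place of $m_{11},m_{21}$.

Let $u\ge0$ be superharmonic in the right half-plane, and suppose that $ru(r)\to\ell$ as $r\to+\infty$. For $r>\kappa$, the function $u$ dominates its Poisson integral:
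\[
 u(r)\ge\frac1\pi\int_\R\frac{r-\kappa}{(r-\kappa)^2+\xi^2}\,u(\kappa+i\xi)\dd\xi.
\]
Multiplying by $r$ and using Fatou's lemma gives $\int u(\kappa+i\xi)\dd\xi\le\pi\ell$.

Take $u=\mu\log|a|$. By \eqref{eq:asymptotics} we obtain the trace inequality $\int\mu\log|a|\dd\xi\le\pi M/2$. Together with \eqref{eq:content} it proves \eqref{eq:eps}. It also proves \eqref{eq:logw} for $\mu=-1$, where $w=|a|^{-1}$. For $\mu=1$ we have $w\le|m_{11}m_{22}|$, and we take the nonnegative harmonic function $u=\log|m_{11}m_{22}|$.
\end{proof}

\section{The locality estimate}\label{sec:locality}

Let $q_1,q_2$ be Schwartz solutions of mass at most $M$, and put $D=\Psi_1\Psi_2^{-1}$. This matrix is entire in $\lambda$ and has the symmetry \eqref{eq:symmetry}. Its first row at $\lambda=0$ is $(\alpha,\beta)$. By \eqref{eq:PsiJost}, outside a discrete subset of the right half-plane,
\begin{equation}\label{eq:factor}
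 D=\bm_1K\bm_2^{-1},\qquad
 K(t,x)=e^{\vartheta\sigma_3}\bm_1(0,0)^{-1}\bm_2(0,0)e^{-\vartheta\sigma_3}.
\end{equation}
The exponentials affect only $K^\off$. The first lemma shows that a bound for this part on the half-disk
\[
 \Delta_\rho=\{|\lambda|<\rho,\ \kappa>0\}
\]
controls $D$ near the origin. For $R\ge0$, let $W_0(\lambda)\ge1$ be the product of the values of $w_1w_2$ at the three points $(t,x)=(0,0)$, $(0,R)$, $(0,-R)$.

\begin{lemma}[Subharmonic averaging]\label{lem:average}
Fix $(t,x)$, and suppose that $\norm{K^\off}\le8hW_0$ almost everywhere on $\Delta_\rho$, for a function $0\le h\le1$. Then, with an absolute constant $C$,
\begin{align}
 \sup_{|\lambda|\le\rho/2}\norm{D(\lambda)}&\le Ce^{CM/\rho},\label{eq:Dbound}\\
 |\beta|^2&\le\frac{Ce^{CM/\rho}}{\rho^3}
 \int_{\Delta_\rho}\kappa\,(\varepsilon_1^2+\varepsilon_2^2+h^2)\dd\kappa\dd\xi.\label{eq:betabound}
\end{align}
\end{lemma}

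\begin{proof}
Put $W=W_0\,w_1(t,x)w_2(t,x)$ and $Z=\varepsilon_1^2+\varepsilon_2^2+h^2$. The diagonal part of $K$ has norm at most $4W_0$. Every off-diagonal term of the product \eqref{eq:factor} contains the off-diagonal part of at least one factor. Therefore \eqref{eq:mbounds} gives
\[
 \norm D\le CW,\qquad \norm{D^\off}^2\le CW^2Z.
\]
Let $\langle\cdot\rangle$ denote the average over $\Delta_\rho$. By \eqref{eq:logw}, $\langle\log W\rangle\le CM/\rho$.

The functions $\log\norm D$ and $\log\norm{D^\off}$ are subharmonic on $\C$. By \eqref{eq:symmetry} they are even in $\kappa$, so their averages over the full disk equal those over $\Delta_\rho$. The first is nonnegative, since $\det D=1$. For $|\lambda|\le\rho/2$ we therefore have
\[
 \log\norm{D(\lambda)}\le4\langle\log\norm D\rangle\le C+CM/\rho.
\]
For the second, the bound $\langle\log(\rho/\kappa)\rangle\le C$ and Jensen's inequality give
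\[
 \log|\beta|^2\le C+2\langle\log W\rangle+\langle\log Z\rangle
 \le C+CM/\rho+\log\langle\kappa Z/\rho\rangle.\qedhere
\]
\end{proof}

The hypothesis holds when the data agree on a long interval.

\begin{proposition}[Locality]\label{prop:locality}
Suppose that $q_1(0)=q_2(0)$ on $[-R,R]$. Let $T>0$ and $\rho=R/(16T)$. Then \eqref{eq:Dbound} holds for $|t|\le T$ and $|x|\le R/4$, and
\begin{equation}\label{eq:locality}
 \sup_{|t|\le T}\int_{-R/4}^{R/4}|\beta(t,x)|^2\dd x
 \le Ce^{CM/\rho}\,\frac{M+R^{-1}}{\rho^2}.
\end{equation}
\end{proposition}

\begin{proof}
Since the data agree, $D(0,\pm R)=\Id$. Hence $K=\bm_1^{-1}\bm_2$ at these two points, and $\norm{K(0,\pm R)}\le4W_0$. By \eqref{eq:factor},
\[
 K_{12}(t,x)=e^{2\vartheta-2\lambda R}K_{12}(0,R),\qquad
 K_{21}(t,x)=e^{-2\vartheta-2\lambda R}K_{21}(0,-R).
\]
For $|t|\le T$, $|x|\le R/4$, and $|\xi|\le\rho$, we have $|\Rea\vartheta|\le\kappa R/2$. Lemma~\ref{lem:average} thus applies with $h=e^{-\kappa R}$. Integrate \eqref{eq:betabound} over $|x|\le R/4$. By \eqref{eq:eps} the terms $\kappa\varepsilon_j^2$ contribute at most $C\rho M$ to the integral. The term $\kappa h^2$ contributes at most $CR\cdot\rho R^{-2}$.
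\end{proof}

The same lemma handles data that are close only in the weak topology.

\begin{proposition}[Weakly convergent data]\label{prop:weak}
Let $q_n$ be Schwartz solutions of mass at most $M$. Suppose that their data are supported in a fixed compact interval and converge weakly in $L^2$. Let $D_{nk}$ and $\beta_{nk}$ refer to the pair $q_n,q_k$. Fix $T$ and a bounded interval $I$. Then
\[
 \lim_{n,k\to\infty}\sup_{|t|\le T}\norm{\beta_{nk}(t)}_{L^2(I)}=0.
\]
Moreover, for every $\rho>0$, the matrix $D_{nk}$ satisfies \eqref{eq:Dbound} on $[-T,T]\times I$ once $n,k$ are large.
\end{proposition}

\begin{proof}
Fix $\rho$, and take $R=0$ in the definition of $W_0$. By Lemma~\ref{lem:potential}(i), $\bm_n(0,0)$ converges uniformly on $\Delta_\rho$. Hence the off-diagonal part of $\operatorname{adj}(\bm_n)\bm_k$ at $(0,0)$ tends to zero uniformly there. We have $|a_n|^{-1}\le W_0$, and $e^{\pm2\vartheta}$ is bounded on $[-T,T]\times I\times\Delta_\rho$. So for large $n,k$, Lemma~\ref{lem:average} applies with a constant $h=h_{nk}\to0$. By \eqref{eq:eps},
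\[
 \limsup_{n,k\to\infty}\sup_{|t|\le T}\norm{\beta_{nk}(t)}_{L^2(I)}^2\le Ce^{CM/\rho}M\rho^{-2}.
\]
Let $\rho\to\infty$.
\end{proof}

\section{Convergence of spin fields and filaments}\label{sec:spin}

We now sum the locality estimate over a sequence of truncations. Choose $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For a smooth solution $q$ and $R\ge1$, let $q^R$ be the Schwartz solution with datum $\chi(x/R)q(0,x)$. Denote its spin field and filament by $S^R$ and $\Gamma^R$. By local continuity, $q^R\to q$, $S^R\to S$, and $\Gamma^R\to\Gamma$ locally uniformly as $R\to\infty$.

Suppose that $\norm{q(0)}_\fM^2\le A$, and let $\Lambda\ge2$. The solutions $q^{\Lambda R}$ and $q^R$ have the same data on $[-R,R]$ and have mass at most $M=2\Lambda AR$. The ratio $M/\rho=32\Lambda AT$ in Proposition~\ref{prop:locality} is therefore independent of $R$. For this pair we obtain
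\begin{equation}\label{eq:step}
 \sup_{|t|\le T}\norm{\beta(t)}_{L^2(-R/4,R/4)}\le C_{A,T,\Lambda}R^{-1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:det}\textup{(i)}]
Let $A=\sup_n\norm{q_{0,n}}_\fM^2$ and $I\subset[-R/4,R/4]$. Summing \eqref{eq:step} over the radii $2^jR$ gives
\[
 \sup_n\sup_{|t|\le T}\norm{d(S_n(t),S_n^R(t))}_{L^2(I)}\le C_{A,T}R^{-1/2}.
\]
For fixed $R$, the sequence $S_n^R$ is Cauchy in $C([-T,T];L^2(I;\Y))$ by Proposition~\ref{prop:weak}. Hence so is $S_n$. Interlacing two approximating sequences shows that the limit depends only on $q_0$.
\end{proof}

In the focusing case $G$ is compact, and this removes the exponential from the estimate.

\begin{proof}[Proof of Theorem~\ref{thm:det}\textup{(iii)}]
Suppose that \eqref{eq:Dbound} holds at a point $(t,x)$. Let $u(\lambda)$ be the logarithm of the operator norm of $D$. It is subharmonic, and it is at most $B=C(1+M/\rho)\ge1$ for $|\lambda|\le\rho/2$. It vanishes on $i\R$, where $D$ is unitary. Comparison with the harmonic measure of the arc in each half-disk gives $u\le CB|\kappa|/\rho$ for $|\lambda|\le\rho/4$. Thus $\norm D\le C$ for $|\lambda|\le\rho/(4B)$. Since $\partial_\lambda D|_{\lambda=0}=F_1(\Gamma_1-\Gamma_2)F_2^{-1}$, Cauchy's estimate yields
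\begin{equation}\label{eq:filament}
 \norm{\Gamma_1-\Gamma_2}\le C(\rho^{-1}+M\rho^{-2}).
\end{equation}
By Proposition~\ref{prop:locality}, for $|t|\le T$ and $|x|\le R/4$,
\[
 \norm{\Gamma_n-\Gamma_n^R}
 \le C_T\sum_{j\ge0}\Bigl(\frac1{2^jR}+\frac1{4^jR^2}\int_{|y|\le2^{j+2}R}|q_{0,n}|^2\dd y\Bigr)
 \le C_T\Bigl(\frac1R+\int\frac{|q_{0,n}|^2}{R^2+y^2}\dd y\Bigr).
\]
Under \eqref{eq:weighted}, which holds for sequences bounded in $\fM$, this tends to zero uniformly in $n$. For fixed $R$, Proposition~\ref{prop:weak} and \eqref{eq:filament} with arbitrarily large $\rho$ show that $\Gamma_n^R$ is locally uniformly Cauchy. We conclude as in (i).
\end{proof}

\section{Local mass in the defocusing case}\label{sec:localmass}

Throughout this section $\mu=1$. To pass from spin fields to solutions, we show that the time-averaged local mass of $q^R$ grows more slowly than any power of $R$. Since now $|\alpha|\ge1$, there is a continuous branch of $\arg\alpha(t,x)$ which vanishes at the origin. We first bound this branch.

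\begin{lemma}[Winding bound]\label{lem:winding}
Under the hypotheses of Proposition~\ref{prop:locality},
\[
 |\arg\alpha(t,x)|\le Ce^{CM/\rho}\qquad\text{for }|t|\le T,\ |x|\le R/4.
\]
\end{lemma}

\begin{proof}
Let $\lambda=i\xi$, so that $\Psi_1,\Psi_2,D\in G$. For their upper left entries, choose arguments that are continuous in $(t,x,\xi)$ and vanish at $t=x=0$. In a matrix from $G$ the off-diagonal entries are strictly smaller in modulus than the diagonal ones. Hence $D_{11}/\bigl((\Psi_1)_{11}\overline{(\Psi_2)_{11}}\bigr)$ has positive real part, and
\[
 |\arg D_{11}-\arg(\Psi_1)_{11}+\arg(\Psi_2)_{11}|<\pi/2.
\]
For either solution, \eqref{eq:PsiJost} gives $e^\vartheta m_{11}(t,x)=\Psi_{11}m_{11}(0,0)+\Psi_{12}m_{21}(0,0)$, and $|m_{21}|<|m_{11}|$ by Lemma~\ref{lem:jost}. Put $f=\log m_{11}=\int_{-\infty}^xqm_{21}/m_{11}\dd y$. In the same way we obtain
\[
 \bigl|\arg\Psi_{11}-\Ima\bigl(\vartheta+f(t,x)-f(0,0)\bigr)\bigr|<\pi/2.
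\]
The terms $\vartheta$ for the two solutions cancel, so
\begin{equation}\label{eq:args}
 \bigl|\arg D_{11}-\Ima\bigl(f_1(t,x)-f_1(0,0)-f_2(t,x)+f_2(0,0)\bigr)\bigr|<3\pi/2.
\end{equation}

Each of these four functions $f$ is holomorphic for $\kappa>0$, is continuous for $\kappa\ge0$, and has nonnegative real part. By \eqref{eq:asymptotics} and the Herglotz representation,
\[
 f(\lambda)=\int_\R\frac{\mathrm d\nu(\eta)}{\lambda-i\eta},\qquad \nu\ge0,\quad\nu(\R)\le M/2.
\]
Fix a nonnegative $\zeta\in C_c^\infty((-1/4,1/4))$ of integral one. Its Cauchy integral is bounded on the half-plane. Letting $\kappa\downarrow0$, we get
\[
 \Bigl|\frac1\rho\int_\R f(i\xi)\zeta(\xi/\rho)\dd\xi\Bigr|\le CM/\rho.
\]
By \eqref{eq:args}, the average of $\arg D_{11}$ against $\rho^{-1}\zeta(\xi/\rho)$ is $O(1+M/\rho)$. Finally, $|D_{11}|\ge1$ on $i\R$, so \eqref{eq:Dbound} and Cauchy's estimate give $|\partial_\xi\arg D_{11}|\le Ce^{CM/\rho}/\rho$ for $|\xi|\le\rho/4$. This bounds the value at $\xi=0$.
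\end{proof}

Each enlargement of the truncation now costs a factor $3$ in local mass, however large the ratio of the radii is.

\begin{proposition}[Growth of local mass]\label{prop:localmass}
Let $q$ be a smooth solution with $\norm{q(0)}_\fM^2\le A$. For $\Lambda\ge2$, $T>0$, and a bounded interval $I$,
\[
 \int_{-T}^T\int_I|q^{\Lambda^j}|^2\dd x\dd t\le C_{A,T,\Lambda,I}\,3^j,\qquad j\ge0.
\]
\end{proposition}

\begin{proof}
Put $R=\Lambda^j$, $q_1=q^{\Lambda R}$, and $q_2=q^R$. By Lemma~\ref{lem:relative} and the identity $Y\alpha_x=q_1^2\bar\beta^2-\bar q_2^2\beta^2$,
\[
 \partial_t\arg\alpha=-2|q_1|^2+2|q_2|^2+\partial_x\Rea\frac Y\alpha
 +\Rea\frac{q_1^2\bar\beta^2-\bar q_2^2\beta^2}{\alpha^2}.
\]
Since $|\beta|<|\alpha|$, it follows that
\begin{equation}\label{eq:three}
 |q_1|^2\le3|q_2|^2-\partial_t\arg\alpha+\partial_x\Rea(Y/\alpha).
\end{equation}
Choose $0\le\phi\in C_c^\infty(\R)$ equal to one on $I$, and put $X_j=\int_{-T}^T\int\phi|q^{\Lambda^j}|^2\dd x\dd t$. Let $j$ be so large that $\phi$ is supported in $[-R/4,R/4]$. Then \eqref{eq:step} gives
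\[
 \int|\phi'||Y|\dd x\le C(\norm{q_1}_2+\norm{q_2}_2)R^{-1/2}\le C.
\]
Integrating \eqref{eq:three} against $\phi$ and using Lemma~\ref{lem:winding}, we obtain $X_{j+1}\le3X_j+C$ with $C$ independent of $j$. The finitely many remaining $X_j$ are bounded by conservation of mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}\textup{(ii)}]
Fix $0<s\le1$, $T$, and a bounded open interval $I$. Give $H^{-s}(I)$ the restriction norm, and put
\[
 \dist(p_1,p_2)=\min_{\theta\in\R}\norm{p_1-e^{i\theta}p_2}_{H^{-s}(I)}.
\]
For two smooth solutions at a fixed time, let $N=1+\norm{q_1}_{L^2(I)}+\norm{q_2}_{L^2(I)}$ and $b=\norm\beta_{L^2(I)}$. By \eqref{eq:relx},
\[
 q_1-\frac\alpha{\bar\alpha}q_2=\Bigl(\frac\beta{\bar\alpha}\Bigr)_x+\frac{\beta\bar\alpha_x}{\bar\alpha^2},
 \qquad \norm{\alpha_x}_{L^1(I)}\le Nb.
\]
Thus the unimodular function $\alpha/\bar\alpha$ varies by at most $2Nb$ on $I$. Replace it by one of its values $e^{i\theta}$. Since $L^1(I)\subset H^{-1}(I)$, we get $\norm{q_1-e^{i\theta}q_2}_{H^{-1}(I)}\le CN^2b$. The $L^2(I)$ norm of the same difference is at most $N$, so interpolation gives
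\begin{equation}\label{eq:dist}
 \dist(q_1,q_2)\le CN^2b^s.
\end{equation}

Choose $\Lambda$ with $\Lambda^{s/2}=6$. By \eqref{eq:dist}, \eqref{eq:step}, and Proposition~\ref{prop:localmass}, for all large $j$,
\[
 \sup_n\int_{-T}^T\dist\bigl(q_n(t),q_n^{\Lambda^j}(t)\bigr)\dd t
 \le C\sum_{\ell\ge j}3^\ell6^{-\ell}\le C2^{-j}.
\]
For fixed $j$, Proposition~\ref{prop:weak} and \eqref{eq:dist} show that $\dist(q_n^{\Lambda^j}(t),q_k^{\Lambda^j}(t))\to0$ uniformly for $|t|\le T$. Hence $\int_{-T}^T\dist(q_n,q_k)\dd t\to0$ as $n,k\to\infty$.

The minimizing phase is the argument of an inner product, so it is measurable in $t$. Consider the Fr\'echet space defined by the increasing seminorms of $L^1([-\ell,\ell];H^{-1/\ell}(-\ell,\ell))$, $\ell\ge1$. Measurable phases $e^{i\theta(t)}$ act on it by isometries, and we have shown that the orbits of $q_n$ form a Cauchy sequence. Along a subsequence we may choose the phases successively so that consecutive distances are summable. This gives a limit, and the distance from it to the orbit of $q_n$ tends to zero along the whole sequence. Interlacing shows that the same limit serves for every approximating sequence.
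\end{proof}

\section{Conservation of the mass density}\label{sec:density}

We return to $\mu=\pm1$. For $q_0\in\fM$, denote the limit in Theorem~\ref{thm:det}(i) by $t\mapsto\Sigma_tq_0$. We show that no mass is lost in this limit when the data are stationary. From now on $I$ is a bounded interval containing $0$.

Let $\varphi_n\ge0$ be standard mollifiers supported in $[-1,1]$, and put
\[
 J_nq=\varphi_n*\bigl(q\min(1,n/|q|)\bigr).
\]
The map $J_n$ commutes with translations and sends $L^2_\loc$ into a bounded subset of $C_b^\infty$. Also $|J_nq|^2\le\varphi_n*|q|^2$, and $J_nq\to q$ in $L^2_\loc$. Therefore
\[
 \norm{J_nq}_\fM^2\le2\norm q_\fM^2,\qquad \varrho(J_nq)\le\varrho(q),
\]
and $\cX^\infty$ is dense in $\cX$ by dominated convergence.

Closed balls of $\fM$ are compact and metrizable in the weak topology of $L^2_\loc$. By Theorem~\ref{thm:det}(i) and a diagonal argument with $J_n$, the map $\Sigma$ is continuous, and hence uniformly continuous, from each such ball to $C(\R;L^2_\loc(\R;\Y))$. In particular, it is measurable.

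Wiener's maximal ergodic inequality \cite{Wiener} gives
\begin{equation}\label{eq:maximal}
 \Prob\bigl(\norm q_\fM^2>A\bigr)\le C\varrho(q)/A,\qquad q\in\cX.
\end{equation}
Thus $\Sigma q_0$ is defined almost surely for $q_0\in\cX$. For $q_0\in\cX^\infty$, the solution is stationary at each time by uniqueness. Taking expectations in $\partial_t|q|^2+2\partial_x\Ima(\bar qq_x)=0$ shows that its mass density is constant.

\begin{proposition}[No loss of mass]\label{prop:density}
For $q_0\in\cX$ and $t\in\R$,
\[
 \E\,\cE_I(\Sigma_tq_0)=|I|\varrho(q_0).
\]
\end{proposition}

\begin{proof}
Let $q_n$ be the smooth solutions with data $J_nq_0$, and let $F_n$ and $S_n$ be their frames and spin fields. Almost surely $S_n(t)\to\Sigma_tq_0$, and $\E\,\cE_I(S_n(t))\le|I|\varrho(q_0)$. Lower semicontinuity and Fatou's lemma give
\begin{equation}\label{eq:forward}
 \E\,\cE_I(\Sigma_tq_0)\le|I|\varrho(q_0).
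\end{equation}
This holds for every $t$ and every stationary field of finite mass density, on any probability space. We shall apply it backwards from time $t$.

Apply \eqref{eq:maximal} to $q_n(t)$. By Fatou's lemma, $\liminf_n\norm{q_n(t)}_\fM<\infty$ almost surely. Fix such a realization. By Lemma~\ref{lem:potential}(ii), there is a subsequence along which $q_n(t)$ is bounded in $\fM$, converges weakly in $L^2_\loc$ to a potential $p\in\fM$ of $\Sigma_tq_0$, and satisfies $F_n(t,0)\to g\in G$. By \eqref{eq:covariance}, the solution $s\mapsto q_n(t+s)$ has the spin field $S_n(t+s)F_n(t,0)^{-1}$. Theorem~\ref{thm:det}(i), applied to these solutions at $s=-t$, gives $\Sigma_{-t}p=(\Sigma_0q_0)g^{-1}$. Hence
\begin{equation}\label{eq:backward}
 \cE_I(\Sigma_{-t}p)=\int_I|q_0|^2\dd x.
\end{equation}
By the second line of \eqref{eq:covariance}, this identity holds for every potential $p$ of $\Sigma_tq_0$.

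These potentials form a circle $\{e^{i\theta}p\}$ which depends measurably on $q_0$. By the first line of \eqref{eq:covariance}, translating $q_0$ translates this circle. Enlarge the probability space and, given $q_0$, choose $p$ uniformly from the circle. Then $p$ is a stationary field, and $|I|\varrho(p)=\E\,\cE_I(\Sigma_tq_0)<\infty$. Now \eqref{eq:backward}, and \eqref{eq:forward} for $p$, give
\[
 |I|\varrho(q_0)=\E\,\cE_I(\Sigma_{-t}p)\le|I|\varrho(p)=\E\,\cE_I(\Sigma_tq_0).\qedhere
\]
\end{proof}

\section{Recovery of the phase and the global flow}\label{sec:phase}

Let $q_{0,n}\in\cX^\infty$ converge to $q_0$ in $\cX$. Denote the solutions, frames, and spin fields by $q_n$, $F_n$, and $S_n$, and put $S=\Sigma q_0$. By \eqref{eq:maximal} and the uniform continuity of $\Sigma$ on balls,
\begin{equation}\label{eq:spinprob}
 S_n\to S\quad\text{in }C([-T,T];L^2(I;\Y))\quad\text{in probability}
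\end{equation}
for all $T$ and $I$. We first use conservation of the density to improve this convergence.

\begin{lemma}[Convergence of the moduli]\label{lem:moduli}
If $t_n\to t$, then
\begin{equation}\label{eq:norms}
 \norm{q_n(t_n)}_{L^2(I)}^2\to\cE_I(S(t))\quad\text{in }L^1(\Omega).
\end{equation}
Moreover, $|q_n|$ converges in $L^2([-T,T]\times I\times\Omega)$.
\end{lemma}

\begin{proof}
Write $X_n$ and $X$ for the two sides of \eqref{eq:norms}. By \eqref{eq:spinprob} and lower semicontinuity, $(X-X_n)_+\to0$ in probability. It is dominated by $X$, so it tends to zero in $L^1$. By Proposition~\ref{prop:density}, $\E X_n=|I|\varrho(q_{0,n})\to\E X$. This proves \eqref{eq:norms}.

Now take $t_n=t$, and pass to a subsequence along which \eqref{eq:spinprob} and \eqref{eq:norms} hold almost surely. Every weak limit point of $q_n(t)$ in $L^2(I)$ is a potential of $S(t)$ and has squared norm $X$. It is therefore a strong limit point. All potentials have the same modulus, so $|q_n(t)|$ converges to this modulus in $L^2(I)$. The whole sequence thus converges in probability. It converges in $L^2(I\times\Omega)$ because $X_n$ is uniformly integrable. The norms in this space are bounded independently of $t$ and $n$, so dominated convergence in $t$ finishes the proof.
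\end{proof}

\begin{lemma}[Convergence of the frames]\label{lem:frames}
There is a random map $F$ such that $F_n(t_n)\to F(t)$ in measure on $I\times\Omega$ whenever $t_n\to t$.
\end{lemma}

\begin{proof}
Let $(\alpha,\beta)$ be the first row of $F_nF_k^{-1}$. Choose a smooth function $h:\C\to[0,1]$ which vanishes only at $1$ and equals one outside the disk of radius $2$. Where $|\alpha|\le2$ we have $|\beta|\le2$. Choose $0\le\phi\in C_c^\infty$ equal to one on $I$ and supported in a bounded interval $I'$.

Differentiate $\int\phi h(\alpha)\dd x$ using \eqref{eq:relt}, and integrate the term containing $Y_x$ by parts. Since $|Y|$ and $|\alpha_x|$ are at most $(|q_n|+|q_k|)|\beta|$, we obtain
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\int\phi h(\alpha)\dd x\Bigr|
 \le C\int_{I'}\Bigl(\bigl||q_n|^2-|q_k|^2\bigr|
 +(1+|q_n|^2+|q_k|^2)\min(|\beta|,1)\Bigr)\dd x.
\]
By Lemma~\ref{lem:moduli}, the functions $|q_n|^2$ converge in $L^1([-T,T]\times I'\times\Omega)$ and hence are uniformly integrable. By \eqref{eq:spinprob}, $\beta\to0$ in measure as $n,k\to\infty$. The right side therefore tends to zero in $L^1([-T,T]\times\Omega)$. At $t=0$, Lemma~\ref{lem:potential}(i) shows that $\alpha\to1$ uniformly on $I'$ in probability. Consequently
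\[
 \E\sup_{|t|\le T}\int_Ih(\alpha)\dd x\longrightarrow0.
\]
Thus $F_nF_k^{-1}\to\Id$ in measure on $I\times\Omega$, uniformly for $|t|\le T$. With respect to a complete right-invariant metric on $G$, the maps $F_n(t)$ are uniformly Cauchy in measure. Each is continuous in $t$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q_{0,n}\to q_0$ be as above, and let $t_n\to t$. From any subsequence we can extract another along which, almost surely, \eqref{eq:norms} holds and $F_n(t_n,x)\to F(t,x)$ for almost every $x\in I$. Fix such a realization, and let $p$ be a weak limit point of $q_n(t_n)$ in $L^2(I)$. By Lemma~\ref{lem:potential}(i), $F(t,\cdot)=F_p\,g$ for some $g\in G$. So $p$ is the upper right entry of $F_xF^{-1}$, which we denote by $q(t)$. Thus there is only one weak limit point. It is a potential of $S(t)=HF(t)$, so its squared norm is $\cE_I(S(t))$, and the convergence is strong.

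It follows that $q_n(t_n)\to q(t)$ in $L^2(I)$ in probability. The uniform integrability supplied by \eqref{eq:norms} gives
\[
 \E\int_I|q_n(t_n)-q(t)|^2\dd x\longrightarrow0.
\]
Hence $\Phi$ maps every sequence in $\R\times\cX^\infty$ that converges in $\R\times\cX$ to a convergent sequence. A map with this property on a dense subset of a metric space has a unique continuous extension. The group law and conservation of $\varrho$ pass to the extension by continuity.
\end{proof}

The proof also identifies the equation solved by the limit. For $B$ in the Lie algebra of $G$ and $h\in C_c^\infty(G)$, put $L_Bh(g)=\partial_sh(e^{sB}g)|_{s=0}$. For smooth solutions, the system \eqref{eq:frame}, whose compatibility condition is \eqref{eq:nls}, is equivalent to
\begin{equation}\label{eq:weak}
\begin{aligned}
 \partial_xh(F)&=(L_Qh)(F),\\
 \partial_th(F)&=\partial_x\bigl[(L_{i\sigma_3Q}h)(F)\bigr]
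 -(L_QL_{i\sigma_3Q}h)(F)-\mu|q|^2(L_{i\sigma_3}h)(F)
\end{aligned}
\end{equation}
for all such $h$. Every term is at most quadratic in $q$, with coefficients that are bounded continuous functions of $F$. The convergence just proved shows that, for every $q_0\in\cX$, \eqref{eq:weak} holds almost surely in $\mathcal D'(\R^2)$.

\begin{proof}[Proof of Corollary~\ref{cor:ap}]
Let $\Xi\subset\R$ be a countable subgroup with the discrete topology. Let $\Omega$ be its compact dual group with Haar measure, and put $(\tau_x\omega)(\xi)=e^{i\xi x}\omega(\xi)$. Identify a series \eqref{eq:planewaves} having frequencies in $\Xi$ with the function $f(\omega)=\sum c_k\omega(\xi_k)$. This is an isometry onto $L^2(\Omega)$. The map sending $f$ to the field $x\mapsto f(\tau_x\omega)$ embeds $L^2(\Omega)$ as a closed subset of $\cX$, and it sends trigonometric polynomials into $\cX^\infty$.

For a trigonometric polynomial, uniqueness shows that the solution has the form $f_t(\tau_x\omega)$. Local continuity shows that $f_t$ is continuous on $\Omega$. The classical solution with datum \eqref{eq:planewaves} corresponds to the trivial character, so it is Bohr almost periodic and has the same Fourier coefficients as $f_t$.

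Trigonometric polynomials are dense in $L^2(\Omega)$. Hence $\Phi_t$ restricts to a continuous, norm preserving group on $L^2(\Omega)$. By density, the groups for different $\Xi$ are consistent. Every sequence in $B^2$ has its frequencies in one countable subgroup, so the resulting map on $\R\times B^2$ is continuous. If $\Xi$ is generated by $\nu$ rationally independent frequencies, then $\Omega=\mathbb T^\nu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
By stationarity, the block $q_0(\cdot-yL)|_{[0,L)}$ is independent of $y$. The datum $q^{(L)}(0)$ is the periodic extension of this block, shifted by a uniform fraction of the period. It is therefore stationary. Given $y$, its expected mass on $I$ is $|I|\varrho(q_0)$. It equals $q_0$ on $I$ unless $y$ lies in a set of measure $O(1/L)$. Hence $q^{(L)}(0)\to q_0$ in $\cX$.

The approximations $J_nq^{(L)}(0)$ are $L$-periodic and converge in $L^2(\R/L\mathbb Z)$. The flow of \cite{Bourgain93} is continuous on this space, so $q^{(L)}(t)=\Phi_tq^{(L)}(0)$. The joint continuity in Theorem~\ref{thm:main} now gives the claim.
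\end{proof}

\end{document}
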